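\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}

\title{Parallel Non-Bipartite Matching in Near-Linear Work\\
and $\tO(n)$ Depth for Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas parallel algorithm that computes a maximum matching of an
arbitrary $n$-vertex graph with $\tO(n^2)$ work and $\tO(n)$
depth.\footnote{$\tO(\cdot)$ suppresses factors polylogarithmic in $n$.}
On dense graphs, the work is near-linear in the size of the input and the depth
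is about its square root. To our knowledge, this is the first algorithm for
non-bipartite matching that combines near-linear work with polynomial
parallelism. The recent almost-linear time algorithms \cite{LLZ26,OAI26} are
sequential, and the known algorithms of polylogarithmic depth need at least the
work of matrix multiplication \cite{KUW86,MVV87,San08}.

The algorithm runs Edmonds' blossom search in rounds. When $K$ augmentations
remain, one round makes $\Omega(K)$ progress while inspecting only $\tO(n)$
edges on average. These edges are sampled from a parallel batch-dynamic expander
decomposition \cite{BGJV25}, using a batched form of the reweighting method of
\cite{LLZ26}.
\end{abstract}

\tableofcontents

\section{Introduction}

Maximum matching in general graphs has been a benchmark for efficient
computation since the work of Edmonds \cite{Edm65}. Its sequential complexity
was almost resolved this year. Li, Li, and Zhang \cite{LLZ26} gave an
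$n^{2+o(1)}$-time algorithm for graphs with $n$ vertices and $m$ edges, and
OpenAI \cite{OAI26} gave an $(n+m)^{1+o(1)}$-time algorithm. Both proceed by a
long sequence of small steps, each depending on the previous one. Parallel
algorithms of polylogarithmic depth have been known since the 1980s
\cite{KUW86,MVV87}. They are algebraic, and the most economical one still has
work about $n^\omega$ \cite{San08}, where $\omega$ is the matrix multiplication
exponent. With the known bounds on $\omega$, this exceeds the input size by a
polynomial factor at every density.

\begin{center}
\fbox{\parbox{0.88\textwidth}{\centering\textbf{Question:} \emph{Can a maximum
matching of a general graph be found with near-linear work and with depth
polynomially smaller than the size of the input?}}}
\end{center}

For bipartite graphs that are dense enough the answer is yes, by the parallel
minimum cost flow algorithm of van den Brand, Gholizadeh, Jiang, and de Vos
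\cite{BGJV25}. That route is closed for general graphs, since the flow linear
program lacks the odd-set constraints.

We give a positive answer for dense general graphs. If $m=\Theta(n^2)$, our
algorithm has work $\tO(m)$ and depth $\tO(\sqrt m)$.

\begin{theorem}[Informal]
A maximum matching of any $n$-vertex graph can be computed by a randomized
algorithm with $\tO(n^2)$ work and $\tO(n)$ depth.
\end{theorem}

The question remains open for sparse graphs, where $n^2$ is not near-linear.
Also, our depth is larger than the $\tO(\sqrt n)$ known for bipartite graphs.

\paragraph{Techniques.}
We build on the algorithm of \cite{LLZ26}. It finds the next edge of an
augmenting path search by sampling, and it adjusts the sampling weight of each
edge it draws. A supermartingale shows that the edges of an optimal solution
never become too unlikely. The search advances by one edge at a time, so there
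can be about $n^2$ dependent steps.

Our contribution is a way to advance by many edges at once. If $K$ augmentations
remain, we find edges that are spread over at least $K$ different parts of the
search structure, using only $O(\log n)$ batches of samples. Between batches we
modify the dual solution so that the parts already hit stop attracting samples.
We also double the sampling rate, which keeps the supermartingale argument
valid. A search then needs $O(n/K)$ rounds, and halving $K$ needs $O(n)$ rounds.
Each batch is drawn in polylogarithmic depth from the expander decomposition of
\cite{BGJV25}.

\subsection{Our Results}

\paragraph{Maximum Matching.}
The algorithm also returns the Gallai--Edmonds decomposition, which certifies
that the matching is maximum.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that, given a simple undirected graph on $n$
vertices, computes a maximum matching and the Gallai--Edmonds decomposition.
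With high probability it uses $\tO(n^2)$ work and $\tO(n)$ depth.
\end{theorem}

Thus $n$ processors solve the problem in $\tO(n)$ time. On dense graphs the work
bound is also smaller, by a subpolynomial factor, than the running times of
\cite{LLZ26,OAI26}. Table~\ref{tab} gives a comparison.

\paragraph{Corollaries.}
Classical reductions carry the bounds over to two further problems. For
$T\subseteq V$, a \emph{$T$-path} joins two distinct vertices of $T$ and has no
inner vertex in $T$.

\begin{corollary}\label{cor:paths}
A maximum family of vertex-disjoint $T$-paths can be computed with high
probability in $\tO(n^2)$ work and $\tO(n)$ depth.
\end{corollary}

\begin{corollary}\label{cor:weights}
Given polynomially bounded nonnegative integer vertex weights, a matching that
covers the largest total weight can be computed with high probability in
$\tO(n^2)$ work and $\tO(n)$ depth.
\end{corollary}

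\subsection{Related Work}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Graphs}&\textbf{Work}&\textbf{Depth}&\\\hline
general&$O(m\sqrt n)$&sequential&\cite{MV80}\\\hline
general&$n^{2+o(1)}$&sequential&\cite{LLZ26}\\\hline
general&$(n+m)^{1+o(1)}$&sequential&\cite{OAI26}\\\hline
general&$n^{\omega+o(1)}$&$\tO(1)$&\cite{San08}\\\hline
bipartite&$\tO(m+n^{1.5})$&$\tO(\sqrt n)$&\cite{BGJV25}\\\hline
general&$\tO(n^2)$&$\tO(n)$&\textbf{Theorem~\ref{thm:main}}\\\hline
\end{tabular}
\caption{Work and depth of exact maximum matching algorithms.}\label{tab}
\end{table}

\paragraph{Sequential Matching.}
Before 2026, the best bounds were $O(m\sqrt n)$ \cite{MV80} and $O(n^\omega)$
\cite{MS04,Har09}. The closest work to ours is \cite{LLZ26}, and we take four
ideas from it. They are edge charges derived from a dual obstruction, random
multiplicative weight updates with a supermartingale analysis, the exemption of
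large blossoms, and sampling from cuts by means of expanders. That paper
attributes the reweighting to a maximum flow algorithm of Li, and its charges to
the work of Goldberg and Karzanov \cite{GK96}. We do not use its theorems, and
we prove everything we need about the weights.

\paragraph{Parallel Matching.}
Besides the randomized algorithms above, there is a deterministic algorithm with
polylogarithmic depth and quasi-polynomial work \cite{ST17}. A
$(1-\varepsilon)$-approximation can be found in depth polynomial in
$1/\varepsilon$ and $\log n$ \cite{FMU22,HS23}, but exactness requires
$\varepsilon\approx1/n$. Our $O(n/K)$ bound on the rounds of a search is an
analogue of the Hopcroft--Karp bound on the length of a shortest augmenting path
\cite{HK73}. The union bound by which we limit the size of a sample is familiar
from filtering algorithms \cite{LMSV11,Ass24}.

\paragraph{Expander Decompositions.}
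Dynamic expander decompositions \cite{SW19} were used in \cite{BLN20} to sample
the edges on which a vertex potential changes. The parallel batch-dynamic
version that we need is due to \cite{BGJV25}, who build on the static parallel
algorithm of \cite{CMGS25}.

\subsection{Open Questions}
We perform the augmentations one after another, and each search moves one layer
per round. Depth $n^{1-\Omega(1)}$ with the same work seems to require changing
both features. It would also be interesting to make the work near-linear on
sparse graphs, and to allow edge weights.

\subsection*{Outline}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains
the ideas. Sections~\ref{sec:sampler} and~\ref{sec:forests} develop the two
tools, and Section~\ref{sec:alg} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Parallel Computing.}
We work in the PRAM model. \emph{Work} counts all operations, and \emph{depth}
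is the length of the longest chain of dependent operations. Sorting, prefix
sums, list ranking, preorder numbering of a forest, and subtree minima and
maxima all take near-linear work and polylogarithmic depth \cite{Jaj92}. An
event holds \emph{with high probability} if it fails with probability at most
$n^{-c}$, for any prescribed constant $c$.

\paragraph{Matchings.}
The input $G=(V,E)$ is simple, $V=\{1,\dots,n\}$, and $n$ is larger than a
suitable constant. We write $\nu$ for the size of a maximum matching. A vertex
set $B$ is \emph{factor-critical} if $G[B-v]$ has a perfect matching for every
$v\in B$. The \emph{Gallai--Edmonds decomposition} has three parts: the vertices
missed by some maximum matching, their other neighbors, and all remaining
vertices \cite{LP86}.

\paragraph{Expanders.}
The volume $\vol(X)$ of a vertex set is the sum of its degrees. A graph is a
\emph{$\phi$-expander} if every vertex set $X$ with at most half of the total
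volume has at least $\phi\vol(X)$ edges leaving it. Apart from standard parallel
primitives, the following is the only outside result needed for
Theorem~\ref{thm:main}.

\begin{lemma}[{\cite[Lemma 4.1]{BGJV25}}]\label{lem:expander}
Let $\phi<1/\log^{c_0}n$ for a sufficiently large constant $c_0$. Consider an
initially empty undirected graph on $O(n)$ vertices that undergoes batches of
edge insertions and deletions, chosen by an adaptive adversary. A randomized
data structure maintains a partition of the edges into subgraphs
$H_1,\dots,H_t$ with $\sum_i|V(H_i)|=\tO(n)$. With high probability, every $H_i$
is a $\phi$-expander. A batch of $b$ updates costs $\tO(1/\phi^4)$ depth and
amortized $\tO(b/\phi^5)$ work.
\end{lemma}

We fix $\phi=1/\log^{c_0+1}n$ and call the $H_i$ \emph{pieces}. The pieces are
stored explicitly, and we mirror their changes in parallel balanced search trees
with subtree sizes \cite{BFS16}. This costs logarithmic factors. It lets us list
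the vertices of all pieces in $\tO(n)$ work, and fetch the $j$-th edge at a
vertex of a piece in $\tO(1)$ time.

\section{Overview}\label{sec:overview}

\subsection{Searching in Rounds}
Edmonds' search grows an alternating forest from the unmatched vertices. Call
its blossoms and its unreached vertices \emph{items}; there are at most $n$ of
them. An edge is \emph{useful} if it leads from a blossom to another item.
Processing a useful edge either reveals an augmenting path or reduces the number
of items. Many useful edges can be processed simultaneously, and the reduction
is proportional to the number of distinct items that they touch.

Suppose that $K$ augmentations remain, and that each round finds edges touching
$K$ items. Then a search lasts $O(n/K)$ rounds, and $K$ searches last $O(n)$
rounds. So $O(n\log n)$ rounds suffice in total, and we can afford $\tO(n)$ work
per round. This is enough to rebuild the forest, but far too little to scan the
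edges.

\subsection{Finding the Edges of a Round}

\paragraph{Charges and Weights.}
The forest defines a tentative dual solution for Edmonds' linear program. The
\emph{charge} of an edge is its slack in this solution, scaled by two, and the
useful edges are those of negative charge. We cannot sample from these alone.
Essentially, an expander decomposition lets us sample from the edges of
\emph{nonzero} charge.

As in \cite{LLZ26}, each edge therefore has a number $x_e$, and we sample it
with probability proportional to $1/x_e$. A sampled edge of positive charge has
$x_e$ doubled with constant probability, and that doubling pays for the wasted
sample. A sampled edge of negative charge has $x_e$ reduced. The expected change
of $x_e$ is roughly proportional to the charge. A maximum matching has negative
total charge, so its edges keep polynomially bounded $x_e$. Any edge whose $x_e$
becomes too large can thus be discarded.

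\paragraph{Raising Items.}
A large batch of useful edges may touch very few items. For instance, all of
them might join the same two blossoms. So whenever an item is touched, we
\emph{raise} its dual values for the rest of the round. The sampled edges, and
all others touching only raised items, then have nonnegative charge. Raising an
item increases the total charge of a matching by little, and that of a maximum
matching stays negative until $2K$ items are raised. At that point the round has
found enough edges.

\paragraph{Sweeping the Rate.}
A batch contains the edge $e$ with probability $\min\{1,\lambda/x_e\}$. If
$\lambda$ is too small, we find nothing. If it is too large, the batch is too
expensive. Moreover, the cap at $1$ then weakens the decrease of $x_e$ on
negative edges, which breaks the supermartingale.

We avoid both problems by starting each round with $\lambda\approx1/n$ and
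doubling $\lambda$ after each batch. Charges only increase during a round, so an
edge that is still negative has escaped all earlier batches. This shows that the
cap never binds on a negative edge. It also shows that a batch contains only
$O(n)$ negative edges in expectation.

\subsection{Organization}
Section~\ref{sec:sampler} constructs the sampler. Section~\ref{sec:forests}
defines forests and charges, and Section~\ref{sec:alg} states and analyzes the
algorithm. The parallel blossom operations are implemented in
Appendix~\ref{app:blossoms}, and the corollaries are proved in
Appendix~\ref{app:cor}.

\section{Parallel Batch-Dynamic Edge Sampling}\label{sec:sampler}

Let $U$ be the smallest power of two that is at least $n^4$, and let $\lambda_0$
be the largest power of two that is at most $1/n$. Given $y\in\{0,1,2\}^V$, call
an edge $uv$ \emph{skew} if $y(u)+y(v)\ne2$.

\begin{lemma}\label{lem:sampler}
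There is a data structure that maintains a set of \emph{active} edges of $G$,
each with a value $x_e\in\{1,2,4,\dots,U/2\}$. It supports the following
operations against an adaptive adversary, each in $\tO(1)$ depth.
\begin{itemize}
\item $\textsc{Update}$: Activates, deactivates, or changes the values of a
batch of $b$ edges, in amortized $\tO(b)$ work.
\item $\textsc{Sample}(y,\lambda)$: Takes $y\in\{0,1,2\}^V$ and a power of two
$\lambda\in[\lambda_0,U]$. Let $W$ be the set of active skew edges, and let
$q_e=\min\{1,\lambda/x_e\}$. The operation returns a set $Z\subseteq W$ such
that, conditioned on everything before the call,
\begin{enumerate}[label=(\alph*)]
\item $\Pr[e\in Z]=q_e$ for every $e\in W$, and
\item $\Pr[Z\cap F=\emptyset]\le\exp(-\sum_{e\in F}q_e)$ for every fixed
$F\subseteq W$.
\end{enumerate}
With high probability, the work is $\tO(n+\sum_{e\in W}q_e)$.
\end{itemize}
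\end{lemma}

\begin{proof}
For each of the $\log_2U$ possible values $x$, we keep a bipartite graph on
$V\times\{L,R\}$. An active edge $uv$ with $u<v$ and value $x$ is stored in this
graph as the edge from $(u,L)$ to $(v,R)$. We maintain each of these graphs with
Lemma~\ref{lem:expander}, which gives the bounds for \textsc{Update}.

To sample, give $(u,L)$ the color $y(u)$ and give $(v,R)$ the color $2-y(v)$.
An edge is skew exactly when its ends have different colors. We treat all pieces
in parallel. Consider a piece $H$ with $s_H$ skew edges. All its edges have the
same $q_e$, which we call $q$, and $1/q$ is an integer.

Choose a color class of largest volume in $H$, and call the vertices of the
other two classes \emph{minor}. Each minor class has at most half of the volume.
Every edge leaving it is skew, and a skew edge leaves at most two classes. So if
$H$ is a $\phi$-expander, the minor vertices have total volume at most
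$2s_H/\phi$.

Every skew edge has a minor end. Let its \emph{owner} be its $L$-end if that end
is minor, and its $R$-end otherwise. Cut the adjacency list of each minor vertex
into blocks of $1/q$ positions, padding the last block with blanks. In each
block, choose one position uniformly and independently. Put the edge in that
position into $Z$ if it is skew and is owned by the vertex.

Each edge of $W$ can be output from exactly one position, which proves (a). A
block from which $f$ edges of $F$ can be output yields none of them with
probability $1-fq\le e^{-fq}$. Multiplying over the blocks proves (b).

The piece $H$ has at most $|V(H)|+2qs_H/\phi$ blocks. Each costs $\tO(1)$ work,
and finding the minor vertices costs $\tO(|V(H)|)$. Summing over all pieces and
all values $x$ gives the work bound.
\end{proof}

\section{Alternating Forests}\label{sec:forests}

\begin{definition}
An \emph{alternating forest} $\cF$ consists of the following.
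\begin{itemize}
\item A partition of $V$ into a set $A$, a set $C$, and a family $\cB$ of
factor-critical sets, called \emph{blossoms}.
\item A perfect matching $M_C$ of $G[C]$.
\item A rooted forest on the nodes $\cB\cup A$. Every root is a blossom, and
every child of a blossom is in $A$. Every $a\in A$ has exactly one child, which
is a blossom. A forest edge between $a$ and $B$ is labelled with an edge of $G$
from $a$ to a vertex of $B$.
\end{itemize}
The \emph{value} of $\cF$ is $\mu=|A|+|C|/2+\sum_{B\in\cB}(|B|-1)/2$. Its
\emph{items} are the blossoms and the vertices of $C$.
\end{definition}

The \emph{initial forest} of a matching $M$ has a singleton root for each
unmatched vertex, $A=\emptyset$, and $M_C=M$. Its value is $|M|$.

An edge is \emph{useful} if it joins two different blossoms, or joins a blossom
to a vertex of $C$. In the first case it \emph{touches} both blossoms. In the
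second case it touches only its end in $C$. An edge between blossoms of
different trees is \emph{augmenting}.

The next two lemmas are parallel versions of Edmonds' operations. They are
proved in Appendix~\ref{app:blossoms}.

\begin{lemma}\label{lem:extend}
Let $S$ be a set of useful edges, none of them augmenting, that touch $\tau$
items in total. In $\tO(n+|S|)$ work and $\tO(1)$ depth,
$\textsc{Extend}(\cF,S)$ computes an alternating forest $\cF'$ of the same value
with these properties.
\begin{enumerate}[label=(\roman*)]
\item Every blossom of $\cF$ is contained in a blossom of $\cF'$, and
$C'\subseteq C$.
\item No edge of $S$ has an end in $C'$. Every edge of $S$ that joins two
blossoms of $\cF$ lies inside one blossom of $\cF'$.
\item $\cF'$ has at least $\tau/2$ fewer items than $\cF$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:expand}
Suppose that $\cF$ has value $\mu$ and arose from an initial forest by $r$ calls
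to \textsc{Extend}. Each of the following can be computed in $\tO((r+1)n)$ work
and $\tO(r+1)$ depth.
\begin{enumerate}[label=(\roman*)]
\item Given one vertex $v_B$ in each blossom $B$, perfect matchings of all the
graphs $G[B-v_B]$.
\item Given an augmenting edge, a matching of size $\mu+1$.
\item Given a vertex $v$ in a blossom, a matching of size $\mu$ that misses $v$.
\end{enumerate}
\end{lemma}

\subsection{Charges}
Let $R$ be a set of items, which we call \emph{raised}. Define
\[
y_R(v)=\begin{cases}
0&\text{if $v$ lies in a blossom that is not raised,}\\
1&\text{if $v$ lies in a raised blossom, or $v\in C$ is not raised,}\\
2&\text{if $v\in A$, or $v\in C$ is raised.}
\end{cases}
\]
An edge is \emph{internal} if both ends lie in the same blossom. The
\emph{charge} of an edge $uv$ is
\[
d_R(uv)=\begin{cases}0&\text{if $uv$ is internal,}\\
y_R(u)+y_R(v)-2&\text{otherwise.}\end{cases}
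\]
We call an edge \emph{negative} or \emph{positive} according to its charge.

\begin{lemma}\label{lem:charge}
Let $\cF$ have value $\mu$, and let $R$ be a set of items.
\begin{enumerate}[label=(\roman*)]
\item Every matching $N$ satisfies $\sum_{e\in N}d_R(e)\le|R|-2(|N|-\mu)$.
\item Enlarging $R$ does not decrease any charge.
\item Every negative edge is useful. A useful edge has nonnegative charge if all
items that it touches are raised.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula $y_R(u)+y_R(v)-2$ gives the charge of every edge, except that it is
too small by $2$ inside an unraised blossom. A blossom $B$ contains at most
$(|B|-1)/2$ edges of $N$. Hence
\[
\sum_{e\in N}d_R(e)\le\sum_{v\in V}y_R(v)+\sum_{B\in\cB\setminus R}(|B|-1)-2|N|
=2|A|+|C|+\sum_{B\in\cB}(|B|-1)+|R|-2|N|.
\]
This is (i). Part (ii) holds because $y_R$ is monotone in $R$.

A negative edge has one end in an unraised blossom. Its other end lies outside
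that blossom and outside $A$, so the edge is useful. If a useful edge joins two
raised blossoms, both ends have $y_R=1$. If it has a raised end in $C$, that end
has $y_R=2$. In both cases its charge is nonnegative, which proves (iii).
\end{proof}

\subsection{Exhaustive Search}
We can afford one search that reads every edge. We use it to verify the answer.

\begin{lemma}\label{lem:verify}
Given a matching $M$, one can decide deterministically in $\tO(n^2)$ work and
$\tO(n)$ depth whether $M$ is maximum. If it is, one also obtains an alternating
forest for which $(\bigcup\cB,A,C)$ is the Gallai--Edmonds decomposition.
\end{lemma}

\begin{proof}
Start with the initial forest of $M$, and repeatedly let $S$ be the set of all
useful edges. If $S$ contains an augmenting edge, then $M$ is not maximum by
Lemma~\ref{lem:expand}(ii). If $S$ is empty, stop. Otherwise call
$\textsc{Extend}(\cF,S)$. Each call removes an item, so there are at most $n$
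calls.

By Lemma~\ref{lem:extend}(i) and (ii), an edge that is useful after a call has
an end that joined $\bigcup\cB$ during that call. So $S$ can be found by
scanning only the edges of these new vertices. Each adjacency list is scanned at
most once, and the bounds follow.

Suppose that no useful edge remains. Then all charges $d_\emptyset$ are
nonnegative, so Lemma~\ref{lem:charge}(i) gives $|N|\le\mu=|M|$ for every
matching $N$. If $|N|=\mu$, the inequality in the proof of that lemma is tight,
so $N$ covers every vertex with $y_\emptyset(v)>0$. Thus every maximum matching
covers $A\cup C$. By Lemma~\ref{lem:expand}(iii), each vertex of $\bigcup\cB$ is
missed by some maximum matching. Finally, every vertex of $A$ has a neighbor in
$\bigcup\cB$, and no vertex of $C$ does.
\end{proof}

\section{Full Algorithm}\label{sec:alg}

The algorithm consists of $O(\log n)$ phases, each of which halves a bound on
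the number of remaining augmentations. A phase is given in
Figure~\ref{alg:phase}. It consists of \emph{searches}, a search consists of
\emph{rounds}, and a round consists of \emph{steps}. Throughout a search, the
forest has value $|M|$.

An edge can leave the sampler in two ways. A \emph{suspended} edge is inactive
until the current search ends. A \emph{retired} edge is inactive until the phase
ends, and it keeps the value $x_e=U$.

\begin{figure}[ht]
\hrule\smallskip
$\textsc{Phase}(M,K)$
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item Create a new sampler in which every edge is active with $x_e=1$.
\item Repeat the following search $K$ times, and then return $M$.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item Let $\cF$ be the initial forest of $M$.
\item \emph{(Start of a round.)} Let $R$ be the set of blossoms with more than
$n/K$ vertices, and let $S=\emptyset$.
\item For $\lambda=\lambda_0,2\lambda_0,\dots,U/2$, as long as $|R|<2K$, perform
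this step.
\begin{enumerate}[label=\roman*.,itemsep=1pt]
\item Let $Z=\textsc{Sample}(y_R,\lambda)$.
\item For all $e\in Z$ in parallel:\\
if $e$ is internal, suspend it;\\
if $d_R(e)>0$, double $x_e$ with probability $d_R(e)/2$, and retire $e$ if
$x_e=U$;\\
if $d_R(e)=-1$, set $x_e=\max\{1,x_e/2\}$;\\
if $d_R(e)=-2$, set $x_e=1$.
\item Add the negative edges of $Z$ to $S$, and add the items they touch to $R$.
\end{enumerate}
\item If $|R|<2K$, the phase \emph{stalls}: return $M$.
\item If $S$ has no augmenting edge, set $\cF=\textsc{Extend}(\cF,S)$ and go to
(b).
\item Otherwise, replace $M$ by a matching of size $|M|+1$ using
Lemma~\ref{lem:expand}(ii), and reactivate all suspended edges.
\end{enumerate}
\end{enumerate}
\hrule
\caption{One phase of the algorithm.}\label{alg:phase}
\end{figure}

\begin{lemma}\label{lem:phase}
Let $1\le K\le n$ be an integer. $\textsc{Phase}(M,K)$ uses expected work
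$\tO(n^2)$ and depth $\tO(n)$. If $\nu-|M|<2K$, then with probability
$1-O(n^{-2}\log n)$ it returns a matching $M'$ with $\nu-|M'|<K$.
\end{lemma}

In this lemma and its proof, we regard the process as stopped at the first
moment when a guarantee of Lemma~\ref{lem:expander} fails. That happens with
probability at most $n^{-3}$, and we count it as a failure of the phase.

\subsection{Correctness}

We first bound the length of a phase. This bound holds for all random choices.

\begin{lemma}\label{lem:rounds}
A phase has at most $3n$ rounds, and hence at most
$T=3n\log_2(U/\lambda_0)=O(n\log n)$ steps.
\end{lemma}

\begin{proof}
Fewer than $K$ blossoms have more than $n/K$ vertices, so a round starts with
$|R|<K$. If the round calls \textsc{Extend}, then $|R|\ge2K$. So the edges of
$S$, which are useful by Lemma~\ref{lem:charge}(iii), touch more than $K$ items.
By Lemma~\ref{lem:extend}(iii), the number of items drops by at least $K/2$.
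Thus a search has at most $2n/K+1$ rounds. There are at most $K\le n$ searches.
\end{proof}

\begin{lemma}\label{lem:sweep}
Consider a step with rate $\lambda$, and an edge $e$ that is not retired at its
start.
\begin{enumerate}[label=(\roman*)]
\item If $e$ has nonzero charge at the start, then
$\Pr[e\in Z]=\min\{1,\lambda/x_e\}$.
\item If $e$ is negative at the end, then it was negative at the start and
$e\notin Z$.
\item If $e$ is negative at the start, then $x_e\ge\lambda$.
\end{enumerate}
Moreover, when a phase stalls, every negative edge is retired.
\end{lemma}

\begin{proof}
Blossoms only grow during a search, so a suspended edge is internal and has
charge zero. An edge of nonzero charge that is not retired is therefore active.
It is also skew for $y_R$, so (i) follows from Lemma~\ref{lem:sampler}(a).

In (ii), the edge was negative at the start by Lemma~\ref{lem:charge}(ii). If it
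had been sampled, all items it touches would now be raised. This contradicts
Lemma~\ref{lem:charge}(iii).

Part (iii) is clear in the first step of a round, since $\lambda_0\le1$. In a
later step, (ii) shows that $e$ was negative in the previous step and was not
sampled. By (i), this requires $x_e>\lambda/2$. Both numbers are powers of two,
so $x_e\ge\lambda$.

A round that stalls has performed the step with $\lambda=U/2$. That step samples
every negative edge that is not retired. By (ii), no such edge is left.
\end{proof}

\begin{lemma}\label{lem:drift}
Consider a step with rate $\lambda$, and an edge $e$ that is not retired and has
charge $d$ at its start. Conditioned on the past, the change $\Delta x_e$ during
the step satisfies $\E[\Delta x_e]\le\lambda d/2+1$.
\end{lemma}

\begin{proof}
If $d=0$, then $x_e$ does not change. If $d>0$, then
$\E[\Delta x_e]\le(\lambda/x_e)(d/2)x_e=\lambda d/2$.

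If $d<0$, then by Lemma~\ref{lem:sweep} the edge is sampled with probability
exactly $\lambda/x_e\le1$. For $d=-2$ we get
$\E[\Delta x_e]=-(\lambda/x_e)(x_e-1)\le-\lambda+1$. For $d=-1$ and $x_e\ge2$ we
get $\E[\Delta x_e]=-\lambda/2$. For $d=-1$ and $x_e=1$ the value does not
change, and $0\le-\lambda/2+1$ because $\lambda\le x_e=1$.
\end{proof}

\begin{lemma}\label{lem:stall}
The probability that a phase stalls while $\nu-|M|\ge K$ is $O(n^{-2}\log n)$.
\end{lemma}

\begin{proof}
Fix a maximum matching $M^*$, and let $Q=\sum_{e\in M^*}x_e$. Whenever
$\nu-|M|\ge K$ and $|R|<2K$, Lemma~\ref{lem:charge}(i) gives
\begin{equation}\label{eq:neg}
\sum_{e\in M^*}d_R(e)\le|R|-2K<0.
\end{equation}
Call a step \emph{good} if, at its start, $\nu-|M|\ge K$ and no edge of $M^*$ is
retired. The good steps form an initial segment of the phase, and whether a step
is good is determined before it samples. Every step starts with $|R|<2K$. So by
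\eqref{eq:neg} and Lemma~\ref{lem:drift}, a good step increases $Q$ by at most
$|M^*|$ in conditional expectation.

Let $Q^*$ be the value of $Q$ after the last good step, or its initial value
$|M^*|$ if there is none. The values $x_e$ change only within steps, so
Lemma~\ref{lem:rounds} gives $\E[Q^*]\le(T+1)|M^*|\le(T+1)n$. If a good step
retires an edge of $M^*$, then it is the last good step and $Q^*\ge U$. By
Markov's inequality, this has probability at most $(T+1)n/U=O(n^{-2}\log n)$.

Suppose that no good step retires an edge of $M^*$, and that the phase stalls
while $\nu-|M|\ge K$. Since $|M|$ never decreases, all steps were good, so no
edge of $M^*$ is retired. By \eqref{eq:neg}, some edge of $M^*$ is negative.
This contradicts the last statement of Lemma~\ref{lem:sweep}.
\end{proof}

\subsection{Complexity Analysis}

\begin{lemma}\label{lem:samples}
The expected sum of $|Z|$ over all steps of a phase is $\tO(n^2)$.
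\end{lemma}

\begin{proof}
A sampled edge is skew, so it is negative, positive, or internal to an unraised
blossom. We count the three kinds separately.

\paragraph{Negative samples.}
In the first step of a round, their expected number is at most
$\lambda_0m\le n$.

Now condition on the state at the start of a step with rate $\lambda$ and raised
set $R$. For a set of items $R'\supseteq R$, let $F(R')$ be the set of edges
that are not retired and have $d_{R'}(e)<0$. Let
$w(R')=\sum_{e\in F(R')}\lambda/x_e$. All edges of $F(R')$ are negative for $R$.
So by Lemma~\ref{lem:sweep}, each is sampled with probability exactly
$\lambda/x_e$. If the step ends with the raised set $R'$, then
$Z\cap F(R')=\emptyset$ by Lemma~\ref{lem:sweep}(ii).

There are at most $2^n$ choices of $R'$. By Lemma~\ref{lem:sampler}(b) and a
union bound, the step ends with a set $R'$ that has $w(R')>2n$ with probability
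at most $2^ne^{-2n}\le e^{-n}$. If the round continues, the edges that the next
step can sample as negative are exactly those of $F(R')$, and their values are
unchanged. The rate doubles, so the expected number of negative samples in that
step is at most $4n+me^{-n}=O(n)$.

By Lemma~\ref{lem:rounds}, the total number $N^-$ of negative samples satisfies
$\E[N^-]=O(nT)=\tO(n^2)$.

\paragraph{Positive samples.}
The sum $\sum_e\log_2x_e$ starts at $0$ and never exceeds $m\log_2U$. A doubling
increases it by $1$, and a negative sample decreases it by at most $\log_2U$. So
there are at most $(m+N^-)\log_2U$ doublings. A positive sample causes a
doubling with probability at least $1/2$. The expected number of positive
samples is therefore at most $2(m+\E[N^-])\log_2U=\tO(n^2)$.

\paragraph{Internal samples.}
An internal edge is suspended when it is sampled, so it is sampled as an
internal edge at most once per search. At that time its blossom is not raised,
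and hence has at most $n/K$ vertices. During a search, the blossoms containing a
given vertex $v$ form an increasing chain. All suspended edges at $v$ thus lie
in the last blossom of this chain that has at most $n/K$ vertices. Since $G$ is
simple, there are at most $n/K$ of them. This gives at most $n^2/K$ internal
samples per search, and at most $n^2$ per phase.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
A phase that does not stall increases $|M|$ by $K$. Together with
Lemma~\ref{lem:stall}, this proves the claim about $M'$.

Each step and each call to \textsc{Extend} has depth $\tO(1)$. An augmentation
after $r$ calls to \textsc{Extend} has depth $\tO(r+1)$, which we charge to the
$r+1$ rounds of its search. By Lemma~\ref{lem:rounds}, the total depth is
$\tO(n)$.

A call to \textsc{Sample} costs $\tO(n+\sum_{e\in W}q_e)$ work. The sum equals
the conditional expectation of $|Z|$. The rest of the step costs $\tO(n+|Z|)$,
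apart from updates to the sampler. These updates consist of $m$ initial
insertions and $O(1)$ updates per sampled edge, including its reactivation. A
call to \textsc{Extend} costs $\tO(n+|S|)$, where $|S|$ is at most the number of
samples in the round. Building initial forests and augmenting cost $\tO(n)$ per
round. The expected work is therefore $\tO(m+nT+\E[\sum|Z|])$, which is
$\tO(n^2)$ by Lemma~\ref{lem:samples}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{run} starts with $M=\emptyset$. It sets $M=\textsc{Phase}(M,K)$ for
$K=2^{\lfloor\log_2n\rfloor},\dots,4,2,1$, and then applies
Lemma~\ref{lem:verify} to $M$.

Initially $\nu\le n/2<2K$. By Lemma~\ref{lem:phase} and induction, with
probability at least $9/10$ no guarantee of Lemma~\ref{lem:expander} fails and
the last phase ends with $\nu-|M|<1$. By Markov's inequality, the work up to the
end of the run, or up to the first such failure, is $\tO(n^2)$ with probability
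at least $9/10$. So with probability at least $4/5$, a run finds and verifies a
maximum matching within $\tO(n^2)$ work and $\tO(n)$ depth.

By Brent's principle \cite{Jaj92}, such a run takes $\tO(n)$ time on $n$
processors. We allow each run this much time, and we start a new run if it does
not finish with a verified matching. The output is always correct, and
$O(\log n)$ runs suffice with high probability.
\end{proof}

\appendix

\section{Parallel Blossom Operations}\label{app:blossoms}

We call the nodes in $A$ \emph{odd}. By default, each odd node is matched to its
child, which covers every node except the roots. To \emph{flip} an odd node is
to match it to its parent instead. Suppose that we flip all odd nodes on the
path from a blossom $P$ up to an uncovered blossom above it. Then the upper
blossom becomes covered, $P$ becomes uncovered, and no other node changes
status.

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
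We first shrink and then grow.

\paragraph{Shrinking.}
Let $S_1$ consist of the edges of $S$ that join two blossoms. By assumption,
these two blossoms always lie in the same tree. \emph{Mark} the forest edge
between a node $z$ and its parent if some edge of $S_1$ has exactly one end in
the subtree of $z$. Store one such edge as the \emph{witness} of $z$.

We find the marks as in \cite{TV85}. Number the nodes in preorder. For each $z$,
consider the edges of $S_1$ with an end in the subtree of $z$, and compute the
smallest and largest number of an opposite end. Compare these two numbers with
the preorder interval of $z$. The components of the marked edges are then found
by pointer jumping.

For every edge of $S_1$, the whole forest path between its ends is marked. No
edge of $S_1$ ends at an odd node. Hence the parent edge and the child edge of
an odd node are either both marked or both unmarked. So a component $X$ with
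more than one node is a subtree whose top node is a blossom, and it contains the
parent and the child of each of its odd nodes. If it has $j\ge1$ odd nodes, it
has $j+1$ blossoms.

\begin{claim}\label{cl:expose}
For every node $z\in X$, the nodes of $X-z$ can be perfectly matched using
forest edges and at most one witness edge.
\end{claim}

\begin{proof}
The default matching covers all of $X$ except its top. If $z$ is a blossom, flip
the odd nodes on the path from $z$ to the top.

Now let $z$ be odd. Its witness joins a blossom $P$ in the subtree of $z$ to a
blossom $P'$ outside that subtree, and both are in $X$. Flip the odd nodes on
the path from $P'$ to the top. This path avoids the subtree of $z$, and only
$P'$ is now uncovered. Remove the edge between $z$ and its child, and flip the
odd nodes on the path from $P$ up to that child. The uncovered nodes are now
$z$, $P$, and $P'$. Add the witness.
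\end{proof}

Let $B_X$ be the set of all vertices in the nodes of $X$, and let $v\in B_X$.
Apply the claim to the node containing $v$, and replace forest edges by their
labels. In each blossom of $X$, exactly one vertex is either $v$ or an end of
one of these edges. Call it the \emph{designated} vertex of that blossom. The
rest of the blossom has a perfect matching, so $B_X$ is factor-critical.

Replace each $X$ by the single blossom $B_X$. It inherits the parent of the top
of $X$, and all children of nodes of $X$ that lie outside $X$. These are all odd
nodes, so the result is an alternating forest. The set $A$ loses $j$ vertices
and $\sum_B(|B|-1)/2$ increases by $j$, so the value is unchanged. The number of
items drops by $j\ge(j+1)/2$. Every touched blossom lies in some $X$, so the
total drop is at least half the number of touched blossoms.

\paragraph{Growing.}
For each edge of $M_C$ with a touched end, choose one touched end $a$ and one
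edge of $S$ at $a$. Remove $a$ and its partner from $C$. Make $a$ an odd child
of the blossom that now contains the other end of the chosen edge. Make the
partner a singleton blossom, which is the child of $a$. The value is unchanged.
The number of items drops by one for each such edge of $M_C$, and each has at
most two touched ends.

Properties (i)--(iii) follow. Only the primitives of Section~\ref{sec:prelim}
are used, on inputs of size $O(n+|S|)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Each call to \textsc{Extend} stores its components, preorder intervals, and
witnesses, which takes $O(n)$ space.

For (i), we undo the calls in reverse order, keeping one designated vertex in
each current blossom. Initially this vertex is $v_B$. To undo a call, discard
the singleton blossoms created by growing. For each blossom $B_X$ created by
shrinking, apply Claim~\ref{cl:expose} to the node containing its designated
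vertex. Output the resulting edges, and designate vertices in the blossoms of
$X$ as above. Whether an odd node is flipped is decided by $O(1)$ comparisons of
preorder intervals. So one call is undone in $\tO(n)$ work and $\tO(1)$ depth.
At the end, all blossoms are singletons.

For (ii), start from the default matching of $\cF$. Flip the odd nodes on the
paths from both ends of the augmenting edge to their roots, and add the
augmenting edge. This gives $|A|+1$ edges of $G$, with at most one end in each
blossom. Let $v_B$ be that end if there is one, and any vertex of $B$ otherwise.
Adding $M_C$ and the matchings from (i) gives a matching of size $\mu+1$.

For (iii), flip only the path from the blossom $B$ containing $v$ to its root.
Set $v_B=v$ and proceed in the same way.
\end{proof}

\section{Proofs of the Corollaries}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:paths}]
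We use Gallai's reduction \cite{Gal61}. Replace each $v\notin T$ by two adjacent
twins, and replace each edge by all edges between the copies of its ends. The
new graph has at most $2n$ vertices. Let $M_0$ be the matching formed by the
twin pairs.

Any $p$ disjoint $T$-paths give $p$ disjoint $M_0$-augmenting paths, and hence a
matching of size $|M_0|+p$. Conversely, for a maximum matching $M$, the
symmetric difference $M\triangle M_0$ contains $|M|-|M_0|$ disjoint
$M_0$-augmenting paths. Identifying twins turns them into disjoint $T$-paths.
We compute $M$ by Theorem~\ref{thm:main} and extract the paths by list ranking.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weights}]
We follow Spencer and Mayr \cite{SM84}. Augmenting never uncovers a vertex, so
some optimal solution is a maximum matching. Take the forest from the proof of
Theorem~\ref{thm:main}, which has no useful edge. For a maximum matching,
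Lemma~\ref{lem:charge}(i) is tight with $R=\emptyset$. So the matching covers
$A\cup C$, uses only edges of charge zero, and has $(|B|-1)/2$ edges inside each
blossom $B$. In particular, it matches $A$ into distinct blossoms. Each of the
other blossoms has one uncovered vertex, which can be chosen freely.

It remains to assign the vertices of $A$ to distinct adjacent blossoms so as to
maximize the sum, over the assigned blossoms, of their smallest vertex weight.
This is a minimum cost maximum flow problem with $O(n)$ vertices, $O(m+n)$
edges, unit capacities, and polynomially bounded integer costs. By
\cite[Theorem 1.2]{BGJV25}, such a problem is solved with high probability in
$\tO(m+n^{1.5})$ work and $\tO(\sqrt n)$ depth.

In each assigned blossom $B$, let $v_B$ be the end of its assignment edge. In
every other blossom, let $v_B$ be a lightest vertex. The assignment edges,
$M_C$, and the matchings from Lemma~\ref{lem:expand}(i) form an optimal
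solution.
\end{proof}

\end{document}
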